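\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}

\title{Large deviations for viscous point vortices and the circulation decay law of a vortex dipole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Freidlin--Wentzell Large Deviations Principle (LDP), in the uniform and H\"older topologies, for the McKean--Vlasov equation of a planar Navier--Stokes flow started from point vortices, as the viscosity $\nu$ tends to zero.

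We then determine how fast a viscous vortex dipole loses circulation. In natural units, for $\nu^{-1/2-\eta}\le t\le\nu^{-1+\eta}$, the fraction lost by time $t$ is asymptotic to
\[
\frac{2}{\sqrt D}\Big(\frac{4}{\sqrt3\,\pi}\log\frac1{\nu t}\Big)^{1/4}\exp\Big(-\frac{D^2}{4\nu t}\Big),
\]
with an explicit constant $D\approx1.28$. We also find the exponential rate at shorter times, down to times of order one. The usual model of two superposed Gaussian vortices has $1$ in place of $D$ in the exponent, so it overestimates the loss by an exponentially large factor.
\end{abstract}

\section{Introduction}

This article concerns the exponentially small amount of vorticity that viscosity carries away from a point vortex at high Reynolds number. We describe the paths this vorticity takes, and we compute the rate at which the two halves of a vortex dipole cancel each other.

The vorticity of a planar viscous fluid solves
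\begin{equation}\label{eq:NS}
\partial_t\omega^\nu+u^\nu\cdot\nabla\omega^\nu=\nu\Delta\omega^\nu,\qquad
u^\nu=K*\omega^\nu,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
For the initial datum $\sum_{j=1}^N\alpha_j\delta_{z_j(0)}$ one has $\omega^\nu=\sum_j\alpha_j\rho_j$, where $\rho_j(t)$ is the law of $X_j(t)$ in the McKean--Vlasov system
\begin{equation}\label{eq:MV}
dX_j(t)=\sum_{k=1}^N\alpha_k\big(K*\rho_k(t)\big)\big(X_j(t)\big)\,dt+\sqrt{2\nu}\,dW_j(t),\qquad X_j(0)=z_j(0).
\end{equation}
Representations of this kind go back to \cite{MP}. As $\nu\to0$, the law $\rho_j(t)$ concentrates on the solution of the point vortex system
\begin{equation}\label{eq:PV}
\dot z_j=\sum_{k\ne j}\alpha_kK(z_j-z_k),
\end{equation}
see \cite{Mar,Gal,CS}. More precisely, $\rho_j(t)$ is close to the Gaussian $G_{\nu t}(\cdot-z_j(t))$, where $G_\tau(x)=(4\pi\tau)^{-1}e^{-|x|^2/4\tau}$. This is proved on bounded time intervals in \cite{Gal}; see also \cite{New}. With corrected centres, the Gaussian description has been extended to much longer times for dipoles \cite{DG}, rotating pairs \cite{ZZ} and vortex crystals \cite{DD}.

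\medskip
The dipole gives the simplest example of a quantity that these approximations do not determine. Identify $\R^2$ with $\mathbb C$ and take
\begin{equation}\label{eq:dipole}
\omega^\nu(0)=2\pi(\delta_{\ii}-\delta_{-\ii}),\qquad
\Lambda^\nu(t):=1-\frac1{2\pi}\int_{\{x_2>0\}}\omega^\nu(t,x)\,dx .
\end{equation}
The pair travels along the real axis, and $\Lambda^\nu(t)$ is the fraction of its circulation that each half has lost. If $\omega^\nu$ is replaced by the two Gaussians, then $\Lambda^\nu(t)$ becomes
\begin{equation}\label{eq:erfc}
\operatorname{erfc}\Big(\frac1{2\sqrt{\nu t}}\Big)\sim2\sqrt{\frac{\nu t}{\pi}}\,\exp\Big(-\frac1{4\nu t}\Big)\qquad\text{as }\nu t\to0.
\end{equation}
This superposition underlies the decay model of Cantwell and Rott \cite{CR}. Dolce and Gallay \cite{DG} prove that it is accurate to $O(\nu t)$ in $L^1$ up to times $\nu^{-1+\eta}$, and they construct corrections of high order. All these errors are far larger than \eqref{eq:erfc}. The decay of dipoles has been studied numerically, for instance in \cite{DR,KX}. For the Lamb dipole, Krasny and Xu \cite{KX} find that convection hardly affects the size of the cores but does affect the circulation. We know of no earlier determination of the asymptotics of $\Lambda^\nu$ at high Reynolds number, even on the logarithmic scale.

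\subsection*{Our contributions}

We solve this problem by treating $\Lambda^\nu(t)$ as the probability of a rare event for \eqref{eq:MV}. The results of \cite{Gal,DG} are used only to control the drift.

\smallskip
\textbf{Large deviations.} Theorem \ref{thm:LDP} is an LDP in path space for each $X_j$. It holds for any number of vortices of any signs, before the first collision in \eqref{eq:PV}. In the rate function the laws are replaced by Dirac masses on the limiting trajectories. This form of the rate function is due to Herrmann, Imkeller and Peithmann \cite{HIP} and, for general coefficients and H\"older topologies, to dos Reis, Salkeld and Tugaut \cite{RST}. Those works need locally Lipschitz coefficients. In \eqref{eq:MV} the typical path lies on a singularity of the limiting drift, and other paths of finite cost can enter and leave the singularities infinitely often. The LDP of \cite{CG} concerns a different limit, in which the number of stochastic vortices grows at fixed viscosity.

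\smallskip
\textbf{The circulation decay law.} Our main result is Theorem \ref{thm:main}. It identifies the exponential rate of $\Lambda^\nu(t)$ for fixed $t$. It shows that
\[
4\nu t\log\Lambda^\nu(t)\longrightarrow-D^2\qquad\text{whenever }1\ll t\le\nu^{-1+\eta},
\]
and it gives an asymptotic equivalent once $t\ge\nu^{-1/2-\eta}$. The constant $D$ is a streamline-averaged distance from a vortex to the boundary of its cell of closed streamlines. We prove that $D>2/\sqrt e>1.21$, so the exponent in \eqref{eq:erfc} is wrong. The Gaussian model lets vorticity diffuse straight to the nearest point of the axis, whereas the true flow carries it around the whole cell many times. The two stagnation points of the dipole produce a factor $(\log(1/\nu t))^{1/4}$.

\smallskip
\textbf{Relation to averaging.} Averaging a weak diffusion along closed streamlines is classical \cite{RY}, \cite[Chapter 8]{FW}, and so is the use of correctors in test functions \cite{PSV}. For a prescribed smooth Hamiltonian, logarithmic asymptotics on intermediate time scales are studied in \cite{Yan}. Here the stream function depends on the unknown law and becomes singular at the starting point. Moreover, we need averaging with \emph{relative} error $o(1)$ for an event of exponentially small probability, up to a separatrix.

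\medskip
Section \ref{sec:prelim} fixes notation and describes the inviscid dipole. Section \ref{sec:MV} collects the properties of the drift. The LDP is proved in Section \ref{sec:LDP} and the decay law in Section \ref{sec:decay}. Two lemmas on ordinary differential equations are in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $x=x_1+\ii x_2$, $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The letters $c,C$ denote positive constants that do not depend on $\nu$ and may change from line to line. The relation $A\asymp B$ means $cB\le A\le CB$, and $A\sim B$ means $A/B\to1$. All estimates are for small $\nu$. We denote by $I_0$ the modified Bessel function and put $E_1(z)=\int_z^\infty e^{-u}u^{-1}du$.

\subsubsection*{Probability}
The filtration is $(\cF_s)$ and $W$ is a standard planar Brownian motion. A family $X^\nu$ satisfies the LDP with good rate function $I$ if $I$ has compact sublevel sets and, for all Borel sets $B$,
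\[
-\inf_{\mathring B}I\le\liminf_{\nu\to0}\nu\log\PP[X^\nu\in B]\le\limsup_{\nu\to0}\nu\log\PP[X^\nu\in B]\le-\inf_{\overline B}I .
\]

\subsubsection*{Spaces and norms}
The space $C^\beta([0,T])$ of planar paths carries the usual $\beta$-H\"older norm. For functions on $\R^2$, $\|\cdot\|_p$ is the $L^p$ norm. The standard bound $\|K*R\|_\infty^2\le C\|R\|_{4/3}\|R\|_4$ and H\"older's inequality give
\begin{equation}\label{eq:interp}
\|K*R\|_\infty\le C\|R\|_1^{1/4}\|R\|_2^{1/2}\|R\|_\infty^{1/4}.
\end{equation}

\subsection{The inviscid dipole}

The point vortices in \eqref{eq:dipole} move to the right with speed $1/2$. In the moving frame the velocity is $v=-\nabla^\perp\psi$, where
\[
\psi(x)=\log\frac{|x+\ii|}{|x-\ii|}-\frac{x_2}2=-\log|w(x)|,\qquad w(x)=\frac{x-\ii}{x+\ii}\,e^{-\ii x/2}.
\]
Thus $v=\nabla\arg w$. Direct computation gives
\begin{equation}\label{eq:w}
\frac{w'}{w}=-\frac{\ii}{2}\,\frac{x^2-3}{x^2+1},\qquad |w'(\ii)|^2=\frac e4,\qquad w''(\ii)=0,\qquad |w''(\pm\sqrt3)|=\frac{\sqrt3}4 .
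\end{equation}
The stagnation points are $\pm\sqrt3$. Put $r=|x-\ii|$ and $k=\psi/x_2$. The function $k$ is smooth away from $\pm\ii$.

In the closed upper half-plane, $\partial_1k$ has the sign of $-x_1$, and $k\to-1/2$ at infinity. On the real axis $k=2/(1+x_1^2)-1/2$. On the imaginary axis $k$ is positive below $\ii$ and has negative derivative above $\ii$. Hence $\{k=0,\ x_2\ge0\}$ is a smooth arc $\cA$ joining the stagnation points. Together with $[-\sqrt3,\sqrt3]$, it bounds the \emph{cell} $\cC=\{x_2>0,\ |w|<1\}$.

The map $w$ is proper from $\cC$ to the unit disc and has a single simple zero. It is therefore conformal, and it extends to a homeomorphism of the closures. Let $g$ be its inverse, and define
\begin{equation}\label{eq:D}
m(Z)=\frac1{2\pi}\int_0^{2\pi}\big|g'(\sqrt Z e^{\ii\vartheta})\big|^2d\vartheta,\qquad
D=\int_0^1\sqrt{m(\varrho^2)}\,d\varrho,\qquad \kappa=\frac4{\sqrt3\,\pi}.
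\end{equation}

\begin{lemma}\label{lem:geom}
The function $m$ is analytic and strictly increasing on $[0,1)$, with $m(0)=4/e$. As $y\downarrow0$,
\begin{equation}\label{eq:m}
m(1-y)\sim\kappa\log(1/y),\qquad m'(1-y)\le C/y,\qquad |m''(1-y)|\le C/y^2 .
\end{equation}
In particular $2/\sqrt e<D<\infty$. Moreover, there is a smooth function $\chi$ on $\cC$ such that
\begin{equation}\label{eq:cell}
v\cdot\nabla\chi=1-m(|w|^2)|w'|^2 .
\end{equation}
With $y=1-|w|^2$, the following bounds hold on $\cC$:
\begin{equation}\label{eq:chi}
cy\le|w'|^2\le C,\qquad|\chi|\le C\log\frac ey,\qquad|\nabla\chi|\le\frac{Cr^3|w'|}{y},\qquad|\Delta\chi|\le\frac{C|w'|^2}{y^2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $g'(w)=\sum_{n\ge0}c_nw^n$. Then $m(Z)=\sum|c_n|^2Z^n$, and \eqref{eq:w} gives $|c_0|^2=4/e$ and $c_1=0$.

Let $d(w)$ be the distance from $w$ to the two distinct points $w(\pm\sqrt3)$. The only zeros of $w'$ in $\overline\cC$ are $\pm\sqrt3$, and they are simple. So $q=|g'|^2$ satisfies $q\sim2/(\sqrt3\,d)$ as $d\to0$. Differentiating $g'=1/(w'\circ g)$ also gives $|\nabla^jq|\le Cd^{-1-j}$ for $j\le2$.

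On the circle $|w|^2=1-y$, each of the two points contributes $(2+o(1))\log(1/y)$ to $\int d^{-1}d\vartheta$. For $j=1,2$ we have $\int d^{-1-j}d\vartheta\le Cy^{-j}$. This proves \eqref{eq:m}. Since $d\ge y/2$, we also get $|w'|^2\ge cy$.

In polar coordinates $w=\varrho e^{\ii\vartheta}$, let $\chi$ be the solution of $\partial_\vartheta\chi=\varrho^2(q-m(\varrho^2))$ with zero mean on each circle. Since $v\cdot\nabla=\varrho^{-2}|w'|^2\partial_\vartheta$, equation \eqref{eq:cell} holds. Explicitly,
\[
\chi=|w|^2\sum_{j\ne l}\frac{c_j\bar c_l\,w^j\bar w^l}{\ii(j-l)} .
\]
This is real analytic, and it vanishes to fourth order at $w=0$ because $c_1=0$. For $\varrho\ge1/2$, the integral bounds above control $\chi$ and its radial derivatives, and the pointwise bounds control its angular derivatives. They give $|\chi|\le C\log(e/y)$, $|\nabla_w\chi|\le C/y$ and $|\Delta_w\chi|\le C/y^2$. Returning to the variable $x$ proves \eqref{eq:chi}.
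\end{proof}

\begin{remark}
With $x=\ii(1+2\zeta)$ one has $w=\sqrt e\,\zeta e^\zeta/(1+\zeta)$. Lagrange inversion then gives
\[
m(Z)=4\sum_{n\ge1}e^{-n}\bigg(\sum_{j=0}^{n-1}\binom n{j+1}\frac{(-n)^j}{j!}\bigg)^2Z^{n-1}.
\]
Numerical quadrature gives $D\approx1.28$. The numerical value plays no role in the proofs.
\end{remark}

\section{McKean--Vlasov equations with Biot--Savart interaction}\label{sec:MV}

\subsection{The process and its drift on bounded time intervals}

Equation \eqref{eq:NS} has a unique solution for every finite initial measure \cite{GG}, and this solution is smooth for $t>0$. For point vortices it decomposes as $\sum_j\alpha_j\rho_j$. Here $\rho_j$ is a probability density that solves the linear equation with drift $u^\nu$ and initial datum $\delta_{z_j(0)}$; see \cite{Gal}. Since $u^\nu$ is divergence free, Nash's estimate gives
\begin{equation}\label{eq:nash}
\|\rho_j(t)\|_\infty\le C(\nu t)^{-1},\qquad\|u^\nu(t)\|_\infty\le C(\nu t)^{-1/2};
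\end{equation}
see \cite{CL}. The diffusions with drift $u^\nu$ started at times $t_0>0$ with laws $\rho_j(t_0)$ are consistent, so they define a process $X_j$ on $(0,\infty)$. By \eqref{eq:nash} the drift is integrable at $t=0$. Hence $X_j$ extends continuously to $t=0$ and solves \eqref{eq:MV}. We always work with this solution.

\begin{theorem}[Gallay \cite{Gal}]\label{thm:G}
Suppose that \eqref{eq:PV} has no collision on $[0,T]$. Then $R(t)=\omega^\nu(t)-\sum_j\alpha_jG_{\nu t}(\cdot-z_j(t))$ satisfies
\[
\|R(t)\|_1\le C\nu t,\qquad\|R(t)\|_2\le C\sqrt{\nu t},\qquad0<t\le T.
\]
\end{theorem}

In \cite{Gal} this appears in a stronger form: each rescaled profile is within $O(\nu t)$ of $G_1$ in an exponentially weighted $L^2$ space, and the centres used for rescaling are exponentially close to $z_j(t)$.

Put $\cZ(t)=\{z_1(t),\dots,z_N(t)\}$ and $u(t,x)=\sum_j\alpha_jK(x-z_j(t))$. By \eqref{eq:interp} and \eqref{eq:nash}, $\|K*R\|_\infty\le C\nu^{1/4}$. Also $K*G_\tau(x)=(1-e^{-|x|^2/4\tau})K(x)$. It follows that on $(0,T]$, for some small $d_0>0$ and every $\delta>0$,
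\begin{gather}
|u^\nu(t,x)|\le C+C/\dist(x,\cZ(t)),\label{eq:u1}\\
u^\nu\to u\quad\text{uniformly on }\{\dist(x,\cZ(t))\ge\delta\},\label{eq:u2}\\
|(x-z_j)\cdot(u^\nu-\dot z_j)|\le C|x-z_j|\big(|x-z_j|+\nu^{1/4}\big)\quad\text{if }|x-z_j|\le d_0.\label{eq:u3}
\end{gather}

\subsection{The drift of the dipole on long time intervals}

Now take the datum \eqref{eq:dipole}, and let $\rho$ be the law of the particle started at $\ii$. By symmetry, $\omega^\nu=2\pi(\rho-\rho^*)$, where $\rho^*(x)=\rho(\bar x)$. Fix $\eta>0$. In this subsection
\[
0<s\le3\nu^{-1+\eta},\qquad\varepsilon=\sqrt{\nu s}.
\]
The next statement is the approximation theorem of \cite[Sections 2--3]{DG}, written in our units. We take the order of their expansion so large that the truncation error is below the viscous error $\nu^2\varepsilon^2$. Their weighted $L^2$ norm controls the two norms used here.

\begin{theorem}[Dolce--Gallay \cite{DG}]\label{thm:DG}
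The mean of $\rho(s)$ is $\ii+\mathsf d(s)$, where $\mathsf d$ is real and
\begin{equation}\label{eq:speed}
\mathsf d'(s)=-2\pi\int(K*\rho^*)_1\,\rho\,dx .
\end{equation}
Let $\Omega(s,\zeta)=\varepsilon^2\rho(s,\ii+\mathsf d(s)+\varepsilon\zeta)$. There are an integer $M$ and Schwartz functions $\Omega_j^0,\Omega_j^1$, independent of $s$ and $\nu$, with zero mass and zero first moments, such that
\[
\Omega_{\rm app}=G_1+\sum_{j=2}^M\varepsilon^j(\Omega_j^0+\nu\Omega_j^1)
\]
satisfies $\|\Omega-\Omega_{\rm app}\|_1+\|\Omega-\Omega_{\rm app}\|_2\le C\nu^2\varepsilon^2$.
\end{theorem}

Let $Y_s$ be the position of the particle in the moving frame, that is, its position minus $\mathsf d(s)$.

\begin{proposition}\label{prop:drift}
We have $Y_0=\ii$ and
\[
dY_s=(v_s+e_s)(Y_s)\,ds+\sqrt{2\nu}\,dW_s,\qquad v_s=-\nabla^\perp\psi_s,\qquad\|e_s\|_\infty\le C\nu^{3/2},
\]
where $\psi_s$ is smooth and odd in $x_2$. For $0\le x_2\le3$, $j\le4$ and $l\le1$,
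\begin{equation}\label{eq:p}
\psi_s=\psi-\tfrac12E_1\Big(\frac{r^2}{4\varepsilon^2}\Big)+p_s,\qquad
|\nabla^j(s\partial_s)^lp_s|\le\frac{C\varepsilon^4}{(\min(r,1)+\varepsilon)^{2+j}} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho_{\rm app}(x)=\varepsilon^{-2}\Omega_{\rm app}((x-\ii)/\varepsilon)$ and $P=-\log|\cdot|*\rho_{\rm app}$. Let $V(s)$ be the right side of \eqref{eq:speed} with $\rho_{\rm app}$ in place of $\rho$. Set
\[
\psi_s(x)=P(x)-P(\bar x)-V(s)x_2 .
\]
The difference $R=\rho(s,\cdot+\mathsf d(s))-\rho_{\rm app}$ has $L^1$, $L^2$ and $L^\infty$ norms at most $C\nu^2\varepsilon^2$, $C\nu^2\varepsilon$ and $C\varepsilon^{-2}$. So $\|K*R\|_\infty\le C\nu^{3/2}$ by \eqref{eq:interp}. Consequently
\[
|\mathsf d'-V|\le C\|K*R\|_\infty+C\varepsilon^{-1}\|R\|_1\le C\nu^{3/2},
\]
and the bound on $e_s$ follows.

The Gaussian contributes $-\log r-\frac12E_1(r^2/4\varepsilon^2)$ to $P$. If a Schwartz function has zero mass and zero first moments, the derivatives of order $j$ of its logarithmic potential are $O((1+|\zeta|)^{-2-j})$. Hence the other terms of $P(x)$ obey the bound in \eqref{eq:p}, and so does $P(\bar x)+\log|x+\ii|$ when $x_2\ge0$.

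It remains to show that $V-1/2$ and $sV'$ are $O(\varepsilon^4)$. The region $r>1$ contributes less than any power of $\varepsilon$ to $V$. On $r\le1$, the function integrated against $\rho_{\rm app}$ is $\partial_2\log|x+\ii|+O(\varepsilon^4)$. Expand the harmonic function $\partial_2\log|x+\ii|$ to third order at $\ii$. The constant term is $1/2$. The terms of degrees one, two and three have zero Gaussian mean, so they contribute $0$, $O(\varepsilon^4)$ and $O(\varepsilon^5)$. The remainder contributes $O(\varepsilon^4)$. The same expansion applies after taking $s\partial_s=\frac12\varepsilon\partial_\varepsilon$.
\end{proof}

The inviscid flow conserves $|w|^2$. Over long times we need an exact first integral of $v_s$, valid also inside the viscous core.

\begin{proposition}\label{prop:Z}
There is a smooth function $Z_s\ge0$ on $\overline\cC$ with $v_s\cdot\nabla Z_s=0$ such that, with $b_\varepsilon=\varepsilon^4/(r^2+\varepsilon^2)$,
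\begin{gather}
\big|Z_s-|w|^2\big|\le C\varepsilon^4,\qquad|\partial_sZ_s|\le C\nu\varepsilon^2,\label{eq:Z1}\\
\big|\Delta Z_s-4|w'|^2\big|\le Cb_\varepsilon,\qquad\big||\nabla Z_s|^2-4Z_s|w'|^2\big|\le Cb_\varepsilon Z_s.\label{eq:Z2}
\end{gather}
Moreover $r^3|v_s-v|\le Cb_\varepsilon$ on $\cC$.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{eq:p}. The function
\[
n(\sigma)=\sigma e^{E_1(\sigma/4)}=n(0)\exp\int_0^{\sigma/4}\frac{1-e^{-z}}{z}\,dz
\]
extends to an increasing diffeomorphism from $\R$ onto $(0,\infty)$. As $\sigma\to\infty$, the difference $n(\sigma)-\sigma$ and its derivatives decay exponentially. Therefore
\[
n^{-1}(\beta n(\sigma))=\beta\sigma+(\beta-1)\Theta(\sigma,\beta),
\]
where $\Theta$ and its derivatives decay exponentially in $\sigma\ge0$, locally uniformly in $\beta>0$.

Put $B=e/4$, $\sigma=r^2/\varepsilon^2$ and $\beta=|w|^2e^{-2p_s}/(Br^2)$. Then $e^{-2\psi_s}=B\varepsilon^2\beta n(\sigma)$. So
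\[
\widetilde Z_s:=B\varepsilon^2n^{-1}\Big(\frac{e^{-2\psi_s}}{B\varepsilon^2}\Big)=|w|^2e^{-2p_s}+B\varepsilon^2(\beta-1)\Theta(\sigma,\beta)
\]
is a first integral of $v_s$. Since $w''(\ii)=0$, we have $|\nabla^j(\beta-1)|\le C(r+\varepsilon)^{2-j}$ for $j\le2$. Together with \eqref{eq:p}, this gives
\begin{equation}\label{eq:Zt}
\big|\nabla^j(\widetilde Z_s-|w|^2)\big|\le C\varepsilon^4(r+\varepsilon)^{-j}\quad(j\le2),\qquad|s\partial_s\widetilde Z_s|\le C\varepsilon^4 .
\end{equation}
Thus $\widetilde Z_s$ is uniformly convex near $\ii$, and it has a unique minimum point $x_s=\ii+O(\varepsilon^3)$ in $\overline\cC$. The function $Z_s=\widetilde Z_s-\widetilde Z_s(x_s)$ also satisfies \eqref{eq:Zt}. This proves \eqref{eq:Z1} and the first bound in \eqref{eq:Z2}.

For the second bound, suppose first that $r\ge\varepsilon$. Then $Z_s\asymp r^2$, and the left side is $O(\varepsilon^4)$ by \eqref{eq:Zt}. If $r\le\varepsilon$, then $\nabla^2Z_s=2B\,\mathrm{Id}+O(\varepsilon^2)$ and $|w'|^2=B+O(\varepsilon^2)$. Taylor expansion at $x_s$ gives $|\nabla Z_s|^2=4BZ_s(1+O(\varepsilon^2))$, as required.
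\end{proof}

\section{Large Deviations Principle}\label{sec:LDP}

\subsection{The main result}

We return to $N$ vortices with no collision on $[0,T]$. For a continuous path $\varphi$, let
\[
O(\varphi)=\{t\in(0,T):\varphi(t)\notin\cZ(t)\}.
\]
If $\varphi(0)=z_j(0)$ and $\varphi$ is locally absolutely continuous on $O(\varphi)$, put
\begin{equation}\label{eq:I}
\mathcal I_j(\varphi)=\frac14\int_{O(\varphi)}|\dot\varphi(t)-u(t,\varphi(t))|^2dt .
\end{equation}
Otherwise put $\mathcal I_j(\varphi)=\infty$. Time spent at any of the vortices costs nothing.

\begin{theorem}\label{thm:LDP}
As $\nu\to0$, the process $X_j$ satisfies the LDP with good rate function $\mathcal I_j$, in $C([0,T])$ and in $C^\beta([0,T])$ for every $\beta\in(0,1/2)$.
\end{theorem}

\subsubsection*{Methodology}
Two nearby particles in a viscous core rotate at very different rates, so we do not compare $X_j$ pathwise with a simpler diffusion. We prove exponential tightness and estimate the probabilities of small tubes directly. Inside a core we only control the distance to the vortex.

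\subsection{Proofs}

Write $X=X_j$ and $\mathcal I=\mathcal I_j$.

\begin{lemma}\label{lem:tight}
For every $\beta<1/2$, the family $X$ is exponentially tight in $C^\beta([0,T])$.
\end{lemma}

\begin{proof}
Fix $\beta'\in(\beta,1/2)$, and let $R$ be the $\beta'$-H\"older seminorm of $\sqrt{2\nu}\,W$. Consider an interval $[s,s+h]$ with $h$ small. Outside the $N$ closed balls of radius $2\sqrt h$ around the points $z_k(s)$, the drift is at most $C/\sqrt h$, by \eqref{eq:u1}.

Follow $X$ until it first meets one of these balls. Skip to its last visit to that ball in $[s,s+h]$, and repeat. Each ball is used at most once, so
\[
|X(s+h)-X(s)|\le4N\sqrt h+C\sqrt h+(N+1)Rh^{\beta'}.
\]
Hence $\|X\|_{C^{\beta'}}\le C(1+R)$. By Fernique's theorem, $\PP[R>L]\le Ce^{-cL^2/\nu}$. Closed balls of $C^{\beta'}$ are compact in $C^\beta$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:local}
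For every continuous path $\varphi$,
\begin{align*}
\lim_{\delta\to0}\limsup_{\nu\to0}\nu\log\PP[\|X-\varphi\|_\infty<\delta]&\le-\mathcal I(\varphi),\\
\liminf_{\nu\to0}\nu\log\PP[\|X-\varphi\|_\infty<\delta]&\ge-\mathcal I(\varphi)\qquad\text{for all }\delta>0 .
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $\varphi(0)=z_j(0)$.

\emph{Step 1. Upper bound.} For $f\in C_c^\infty(O(\varphi);\R^2)$, the random variable
\[
\exp\bigg(\frac1\nu\int_0^T\big(-\dot f\cdot X-f\cdot u^\nu(t,X)-|f|^2\big)dt\bigg)
\]
is the terminal value of an exponential martingale, and it has mean one. By Chebyshev's inequality and \eqref{eq:u2}, the first limit in the lemma is at most
\[
-\int_0^T\big(-\dot f\cdot\varphi-f\cdot u(t,\varphi)-|f|^2\big)dt .
\]
The supremum over $f$ of this integral is $\mathcal I(\varphi)$, by the Riesz representation theorem.

\emph{Step 2. Moving a path off the vortices.} Suppose that $\mathcal I(\varphi)<\infty$, and put $d(t)=\min(\dist(\varphi(t),\cZ(t)),d_0)$. Since $x\cdot K(x)=0$, we have $|\dot d|\le|\dot\varphi-u(t,\varphi)|+C$ on $O(\varphi)$. So $d\in H^1(0,T)$, and $\dot d=0$ almost everywhere on $\{d=0\}$.

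Let $h\le1$. Take two points at distances $d_1,d_2\in(0,d_0]$ from $z_k(s)$ and $z_k(s+h)$, respectively. They can be joined during $[s,s+h]$ by a spiral $z_k+\varrho e^{\ii\vartheta}$ with $\varrho$ affine and
\[
\dot\vartheta=\frac{\alpha_k}{2\pi\varrho^2}+\vartheta_0,\qquad|\vartheta_0|\le\frac\pi h .
\]
The action of this spiral is at most $C(d_1^2+d_2^2)/h$.

Divide $[0,T]$ into closed intervals of a small length $h$. Call an interval bad if $d$ vanishes somewhere on it. On a bad interval $J$, the path stays near a single vortex and $\sup_Jd^2\le h\int_J\dot d^2$. At each positive grid point where $d=0$, move $\varphi$ to distance $h^2$ from the vortex. On each bad interval other than $[0,h]$, replace $\varphi$ by a spiral.

The resulting path on $[h,T]$ avoids the vortices, and its uniform distance from $\varphi$ tends to zero with $h$. The spirals have total action at most $C\int_{\rm bad}\dot d^2+Ch^2$. This tends to zero, because the bad intervals lie within distance $h$ of $\{d=0\}$.

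Given $x$ with $h/4\le|x-z_j(h/2)|\le h$, extend the path to $[h/2,h]$ by a spiral starting at $x$. This costs at most $Ch+C\int_0^h\dot d^2$. Call the extended path $\varphi^x$. Uniformly in $x$, its action is at most $\mathcal I(\varphi)+o(1)$ as $h\to0$. For fixed $h$, the paths $\varphi^x$ stay a uniformly positive distance from the vortices.

\emph{Step 3. Lower bound.} Define $\QQ$ by Girsanov's theorem, adding the following drift to $X$.

On $[0,h/2]$, add $(X-z_j)/|X-z_j|$. By \eqref{eq:u3}, as long as $\varrho=|X-z_j|\le d_0$, the process $\varrho$ has drift $1+\nu/\varrho+O(\varrho+\nu^{1/4})$ and diffusion coefficient $\sqrt{2\nu}$. So for fixed small $h$, with $\QQ$-probability tending to one, $\varrho\le h$ on $[0,h/2]$ and $\varrho(h/2)\ge h/4$.

On that event, put $x=X(h/2)$ and add the drift $\dot\varphi^x-u^\nu(t,X)$ until $X$ leaves a fixed narrow tube around $\varphi^x$. Inside the tube, $X-\varphi^x$ is $\sqrt{2\nu}$ times a Brownian motion.

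Hence $B=\{\|X-\varphi\|_\infty<\delta\}$ satisfies $\QQ[B]\to1$ if $h$ is small. The relative entropy $\mathrm{Ent}(\QQ|\PP)$ is $(4\nu)^{-1}$ times the expected squared $L^2$ norm of the added drift. By \eqref{eq:u2},
\[
\limsup_{h\to0}\limsup_{\nu\to0}\nu\,\mathrm{Ent}(\QQ|\PP)\le\mathcal I(\varphi).
\]
The entropy inequality $\QQ[B]\log\PP[B]\ge-\mathrm{Ent}(\QQ|\PP)-\log2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LDP}]
Matching local bounds and exponential tightness give the LDP in $C([0,T])$ with a good rate function \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}. Apply its lower bound to the complements of the compact sets in Lemma \ref{lem:tight}. This shows that paths of finite action belong to $C^\beta$. Exponential tightness in $C^\beta$ then transfers the LDP to that topology \cite[Lemma 4.1.5 and Corollary 4.2.6]{DZ}.
\end{proof}

\section{The circulation decay law}\label{sec:decay}

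\subsection{The main result}

Recall $\Lambda^\nu$ from \eqref{eq:dipole} and $D,\kappa$ from \eqref{eq:D}. Define
\[
\Pi(\tau)=\frac2{\sqrt D}\Big(\kappa\log\frac1\tau\Big)^{1/4}\exp\Big(-\frac{D^2}{4\tau}\Big).
\]

\begin{theorem}\label{thm:main}
Fix $\eta\in(0,1/4)$. Let $\nu\to0$, and let $0<t=t(\nu)\le\nu^{-1+\eta}$.
\begin{enumerate}
\item[(i)] If $t$ is fixed, then
\[
\nu\log\Lambda^\nu(t)\longrightarrow-\inf\{\mathcal I(\varphi):\varphi\text{ meets the real axis}\},
\]
where $\mathcal I$ is the action \eqref{eq:I} on $[0,t]$ for the particle started at $\ii$.
\item[(ii)] If $t\to\infty$, then $4\nu t\log\Lambda^\nu(t)\to-D^2$.
\item[(iii)] If $t\ge\nu^{-1/2-\eta}$, then $\Lambda^\nu(t)\sim\Pi(\nu t)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For circulations $\pm\Gamma$ at distance $d$, replace $\nu$ by $2\pi\nu/\Gamma$ and $\nu t$ by $4\nu t/d^2$. The restriction $t\le\nu^{-1+\eta}$ is the range of Theorem \ref{thm:DG}. We make no claim when $\nu t$ stays bounded away from zero, and we do not determine the prefactor for $t\le\nu^{-1/2}$.
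\end{remark}

Let $T_0$ be the first time at which the particle meets the real axis. The drift is symmetric under reflection in that axis. So after $T_0$ the particle is equally likely to be on either side, and
\begin{equation}\label{eq:refl}
\Lambda^\nu(t)=1-\PP[(Y_t)_2>0]+\PP[(Y_t)_2<0]=\PP[T_0\le t].
\end{equation}

\subsubsection*{Methodology}
We stop the particle just before it leaves the cell. We compare the stopping time with the exit time of an averaged diffusion, whose lower tail can be computed. The comparison uses test functions with two-sided bounds on their logarithmic derivatives, so that every error is a relative error. Finally, we show that the stopped particle reaches the axis at negligible further cost.

\medskip
Throughout this section we write
\[
\tau=\nu t,\qquad\theta=\frac D{2\tau},\qquad\lambda=\theta^2,\qquad\ell=\log t .
\]
Thus $\lambda\tau=\theta D/2=D^2/4\tau$. We work in one of two regimes, each with its own stopping distance $a$:
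\begin{align*}
&\text{(A)}\quad\nu^{-1/2-\eta}\le t\le\nu^{-1+\eta},&&a=\tau\nu^{\eta/2};\\
&\text{(B)}\quad t\to\infty,\ \ t\le\nu^{-3/5},&&a=t^{-2/3}.
\end{align*}
In both regimes $\log(1/a)\asymp\ell$, and each of $\tau$, $\tau^2/a$ and $\sqrt\nu/a$ is at most $t^{-c}$. Define
\[
T_*=\inf\{s\le3t:Z_s(Y_s)=1-a\},\qquad\xi=\lambda(\tau-\nu T_*),
\]
with $T_*=\infty$ and $\xi=-\infty$ if the set is empty. By \eqref{eq:Z1}, the particle stays in $\cC$ up to time $T_*\wedge3t$. In particular,
\begin{equation}\label{eq:upper}
\PP[T_0\le t]\le\PP[\xi\ge0].
\end{equation}

\subsection{The averaged exit time}

Let $\mathsf B$ be a planar Brownian motion with generator $\Delta$. Write $\E_Z$ for the expectation when $|\mathsf B_0|^2=Z$. Let $\overline T$ be the integral of $m(|\mathsf B|^2)$ up to the first time at which $|\mathsf B|^2=1-a$. This is the averaged counterpart of $\nu T_*$. By the Feynman--Kac formula,
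\begin{equation}\label{eq:Phi}
\E_0e^{-z\overline T}=\frac1{\Phi_z(1-a)}\quad(z\ge0),\qquad\text{where}\quad4(Z\Phi_z')'=zm\Phi_z,\quad\Phi_z(0)=1,
\end{equation}
and $\Phi_z$ is regular at $Z=0$.

\begin{lemma}\label{lem:avg}
In regime (A), let $f$ be continuous, with $e^{-u}f(u)$ integrable. Then
\[
\frac{\E_0f(\lambda(\tau-\overline T))}{\Pi(\tau)}\longrightarrow\int_\R e^{-u}f(u)\,du .
\]
In regime (B), for every $q>0$,
\[
\log\E_0e^{q\lambda(\tau-\overline T)}=(q-2\sqrt q+o(1))\lambda\tau.
\]
\end{lemma}

\begin{proof}
The second assertion follows from \eqref{eq:Phi} and \eqref{eq:WKBlog}.

For the first, we use a classical property of diffusion hitting times \cite{Kent}. The function $z\mapsto\Phi_z(1-a)$ is entire. It has order at most $1/2$, by comparison of its power series with that of a Bessel function. Its zeros are Dirichlet eigenvalues of $m^{-1}\Delta$ on a disc, so they are negative. By Hadamard's theorem, $\overline T$ has the law of a sum of independent exponential variables. It therefore has a log-concave density. The same is true under the tilted law $\widetilde\PP$, whose density with respect to $\PP_0$ is $\Phi_\lambda(1-a)e^{-\lambda\overline T}$.

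Put $\varsigma^2=D/(4\theta^3)$. In regime (A) we have $a\,\theta\log\theta\to0$, so \eqref{eq:WKB} applies to every parameter asymptotic to $\lambda$. For fixed real $z$ it gives
\[
\widetilde\E\,e^{z(\tau-\overline T)/\varsigma}
\sim\exp\Big(\frac{z\tau}\varsigma-D\big(\sqrt{\lambda+z/\varsigma}-\theta\big)\Big)\longrightarrow e^{z^2/2}.
\]
So $(\tau-\overline T)/\varsigma$ is asymptotically standard normal under $\widetilde\PP$. Log-concave densities that converge weakly to a continuous density converge uniformly \cite[Proposition 2]{CuS}. Since $\lambda\varsigma=\sqrt{D\theta}/2\to\infty$, dominated convergence yields
\[
\E_0f(\lambda(\tau-\overline T))=\frac{e^{\lambda\tau}}{\Phi_\lambda(1-a)\,\lambda\varsigma\sqrt{2\pi}}\Big(\int_\R e^{-u}f(u)\,du+o(1)\Big).
\]
By \eqref{eq:WKB}, the factor in front is asymptotic to $\Pi(\tau)$.
\end{proof}

\subsection{Averaging with small relative error}

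Call a smooth function $f:\R\to(0,\infty)$ \emph{admissible} if
\[
cf\le f'\le Cf,\qquad|f''|\le Cf,\qquad f(u)\le Ce^{3u/4}\quad\text{for }u\le0 .
\]
We set $f(-\infty)=0$.

\begin{proposition}\label{prop:comp}
For admissible $f$,
\[
\E f(\xi)+O(e^{-5\lambda\tau/4})=e^{\delta_\nu}\,\E_0f(\lambda(\tau-\overline T)),
\]
where $\delta_\nu=o(1)$ in regime (A) and $\delta_\nu=o(\lambda\tau)$ in regime (B).
\end{proposition}

\begin{proof}
\emph{Step 1. The averaged solution.} Let $h(\sigma,Z)=\E_Zf(\lambda(\sigma-\overline T))$. As a function of $\sigma$ and the starting point of $\mathsf B$, it is a smooth radial solution of $m\,\partial_\sigma h=\Delta h$. So it is smooth in $Z$ down to $Z=0$, and
\begin{equation}\label{eq:h}
mh_\sigma=4(Zh_Z)_Z,\qquad h(\sigma,1-a)=f(\lambda\sigma).
\end{equation}
Admissibility gives $h_\sigma\asymp\lambda h$ and $|h_{\sigma\sigma}|\le C\lambda h_\sigma$. Also $c\le m\le C\ell$ on $[0,1-a]$. Put $\mu=\lambda/(1+\theta\sqrt Z)$. Then
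\begin{equation}\label{eq:hb}
c\mu h\le h_Z\le C\ell\mu h,\qquad|h_{\sigma Z}|\le C\lambda h_Z,\qquad Z|h_{ZZ}|\le C\ell\lambda h .
\end{equation}
The first bound is Lemma \ref{lem:ric}. The second follows by differentiating $4Zh_Z=\int_0^Zmh_\sigma$ in $\sigma$. The third follows from \eqref{eq:h}.

\emph{Step 2. The corrected test function.} Write $Z=Z_s(x)$, $y=1-Z$ and $b=\tau^2/(r^2+\tau)$. We work on $\{0<s\le3t,\ y\ge a\}$. There $y\asymp1-|w|^2$, so \eqref{eq:chi} holds with this $y$. We also have $b_\varepsilon\le Cb$ and
\begin{equation}\label{eq:b}
\frac b{|w'|^2}\le\frac{Cb}y\le C\Big(\tau+\frac{\tau^2}a\Big)\longrightarrow0 .
\end{equation}
By \eqref{eq:Z2}, it follows that $|\nabla Z|^2\asymp Z|w'|^2$.

Let $\cG=\partial_s+(v_s+e_s)\cdot\nabla+\nu\Delta$. We insert the corrector in the time variable:
\[
H(s,x)=h\big(\tau-\nu s+\nu\chi(x),\,Z_s(x)\big).
\]
Since $v_s\cdot\nabla Z=0$,
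\begin{align*}
\nu^{-1}\cG H={}&h_\sigma\big((v_s+e_s)\cdot\nabla\chi-1\big)+h_Z\Delta Z+h_{ZZ}|\nabla Z|^2\\
&+\nu^{-1}h_Z\big(\partial_sZ+e_s\cdot\nabla Z\big)\\
&+\nu h_\sigma\Delta\chi+2\nu h_{\sigma Z}\nabla\chi\cdot\nabla Z+\nu^2h_{\sigma\sigma}|\nabla\chi|^2 .
\end{align*}
In the first line, replace $v_s+e_s$, $\Delta Z$ and $|\nabla Z|^2$ by $v$, $4|w'|^2$ and $4Z|w'|^2$. By \eqref{eq:cell} and \eqref{eq:h}, the result is
\[
h_\sigma|w'|^2\big(m(Z)-m(|w|^2)\big)=O\big(\lambda\tau^2|w'|^2H/y\big).
\]
The errors made in this replacement are bounded by Proposition \ref{prop:Z}, \eqref{eq:chi} and \eqref{eq:hb}. The same estimates bound the second and third lines. Using $\tau^2\le Cb$, $|w'|\ge cy$ and $\mu\sqrt Z\le\theta$, we obtain
\begin{equation}\label{eq:res}
|\cG H|\le C\nu\ell\,(R_1+R_2+R_3)H,
\end{equation}
where the three lines contribute, respectively,
\[
R_1=\lambda(b+\nu^{3/2})\frac{|w'|}y,\qquad R_2=(\tau+\sqrt\nu)\mu,\qquad
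R_3=\nu\lambda|w'|^2\Big(\frac\theta y+\frac{1+\nu\lambda}{y^2}\Big).
\]

We also record the end values of $H(s,Y_s)$. As $s\to0$, it tends to $h(\tau,0)$. If $T_*\le3t$, its value at $T_*$ is
\[
f(\xi+\lambda\nu\chi)=f(\xi)e^{O(\lambda\nu\ell)}.
\]
Here $\lambda\nu\ell$ is $o(1)$ in regime (A) and $o(\lambda\tau)$ in regime (B). If $T_*=\infty$, its value at $3t$ is at most $f(\lambda(-2\tau+C\nu\ell))\le Ce^{-5\lambda\tau/4}$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\E H(T_*\wedge3t,Y_{T_*\wedge3t})=e^{\delta_\nu}h(\tau,0),
\end{equation}
with $\delta_\nu$ of the size stated in the proposition.

\emph{Step 3. Regime (B).} Here $\tau\le t^{-2/3}$, $\nu\le t^{-5/3}$, $\nu\theta\le C/t$ and $y\ge t^{-2/3}$. So $R_1+R_2+R_3\le C\lambda t^{-1/3}$. By \eqref{eq:res}, the two processes
\[
\exp(\pm C\nu\lambda\ell t^{-1/3}s)\,H(s,Y_s)
\]
are a bounded submartingale and a bounded supermartingale up to time $T_*\wedge3t$. This gives \eqref{eq:goal} with $|\delta_\nu|\le C\lambda\tau\ell t^{-1/3}$.

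\emph{Step 4. Regime (A).} The residual is now too large to be bounded by its supremum. We absorb it using the weight
\[
\cW=|w'|^2\Big(\mu+\frac\theta y+\frac1{y^2}\Big).
\]
In this regime $\nu\lambda\le C\nu^{2\eta}$ and $\nu^{3/2}\le\tau^2$. So $R_3\le C\nu\lambda\cW$. Since $|w'|^2\ge cy$, we have $\mu\le C\cW$, and hence $R_2\le C\sqrt\tau\,\cW$.

If $Z\le1/2$, then $1+\theta\sqrt Z\le C\theta(r+\sqrt\tau)$, and so $R_1\le C\lambda b\le C\sqrt\tau\,\mu$. If $Z\ge1/2$, then $R_1\le C|w'|/y$, while
\[
\cW\ge2|w'|^2\sqrt\theta\,y^{-3/2}\ge c\sqrt\theta\,|w'|/y .
\]
In both cases $R_1\le C\sqrt\tau\,\cW$. Thus
\begin{equation}\label{eq:resA}
|\cG H|\le C\ell\nu^{\eta/2}\,\nu\cW H .
\end{equation}

Let $Q(Z)=\log(1+\lambda Z)-\log(1-Z)$ and $J=Q(Z_s(x))$. Then
\[
Q'=\frac\lambda{1+\lambda Z}+\frac1y\le C\cW,\qquad(ZQ')'=\frac\lambda{(1+\lambda Z)^2}+\frac1{y^2},
\]
and $|w'|^2Z(Q'^2+|Q''|)\le C\cW$. By Proposition \ref{prop:Z}, \eqref{eq:hb} and \eqref{eq:b},
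\begin{gather*}
\nu^{-1}\cG J=4|w'|^2(ZQ')'+o(\cW),\qquad|\nabla J|^2\le C\cW,\\
\nabla J\cdot\nabla\log H=Q'\frac{h_Z}h|\nabla Z|^2+\nu Q'\frac{h_\sigma}h\nabla Z\cdot\nabla\chi\ge c|w'|^2\mu ZQ'-C\nu\lambda\cW .
\end{gather*}
We claim that
\[
(ZQ')'+\mu ZQ'\ge c\Big(\mu+\frac\theta y+\frac1{y^2}\Big).
\]
If $\lambda Z\le1$, this holds because $(ZQ')'\ge\lambda/4$. If $\lambda Z\ge1$, it holds because $ZQ'\ge c/y$, $\mu\ge\theta/2$ and $(ZQ')'\ge y^{-2}$. It follows that
\[
\nu^{-1}\cG J+2\nabla J\cdot\nabla\log H\ge c\cW .
\]

For a real number $\gamma$,
\[
\frac{\cG(e^{\gamma J}H)}{\nu e^{\gamma J}H}=\frac{\cG H}{\nu H}+\gamma\big(\nu^{-1}\cG J+2\nabla J\cdot\nabla\log H\big)+\gamma^2|\nabla J|^2 .
\]
Take $\gamma=\pm\nu^{\eta/4}$. By \eqref{eq:resA}, the right side has the sign of $\gamma$. So $e^{\gamma J}H$, evaluated along $Y$, is a bounded submartingale for $\gamma>0$ and a bounded supermartingale for $\gamma<0$. Since $0\le J\le C\ell$, we have $e^{\gamma J}\to1$ uniformly. Optional stopping gives \eqref{eq:goal} with $\delta_\nu=o(1)$.
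\end{proof}

\subsection{From the edge of the cell to the axis}

At time $T_*$ the particle may be near the arc $\cA$, far from the axis. It may then cross $\cA$ and be left behind by the dipole. The next lemma covers this possibility as well.

\begin{lemma}\label{lem:last}
The following bounds hold uniformly on $\{T_*\le t\}$. In regime (A), for every $\delta>0$,
\[
\PP\big[T_0\le T_*+\delta/(\nu\lambda)\,\big|\,\cF_{T_*}\big]\ge1-o(1).
\]
In regime (B),
\[
\PP\big[T_0\le T_*+\sqrt t\,\big|\,\cF_{T_*}\big]\ge ce^{-Ca^2/\nu}=e^{-o(\lambda\tau)} .
\]
\end{lemma}

\begin{proof}
Put $\Psi_s=\psi_s(Y_s)$. Then $\Psi_{T_*}\sim a/2$. We only consider times in $[T_*,T_0\wedge3t]$ before $|\Psi|$ reaches a small fixed constant. At such times $Y$ lies in $\Sigma=\{0\le x_2\le3,\ r\ge r_0\}$ for some $r_0>0$, because $|\psi|$ is bounded below on $\{x_2=3\}$ and near $\ii$.

Let $k_s=\psi_s/x_2$. By Proposition \ref{prop:drift}, on $\Sigma$,
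\[
|v_s-v|\le C\tau^2,\qquad\|k_s-k\|_{C^2}\le C\tau^2,\qquad|\partial_sk_s|\le C\nu\tau,\qquad|\cG\psi_s|\le C\nu\sqrt\tau .
\]
For stopping times $S\le S'$ in this range, put $A=\int_S^{S'}|v_s(Y_s)|^2ds$. The quadratic variation of $\Psi$ on $[S,S']$ is $2\nu A$. Expectations below are conditional on $\cF_S$.

\emph{Step 1. Time spent near the stagnation points.} We claim that
\begin{equation}\label{eq:time}
\E[S'-S]\le C\ell\,(1+\E A).
\end{equation}
In regime (B) we assume here that $a/4\le\Psi\le a$ on $[S,S']$. By It\^o's formula, it is enough to find a function $F$ with $|F|\le C\ell$ and $\cG F\ge c-C\ell|v_s|^2$.

In regime (B), take $F=\chi$. By \eqref{eq:cell} and \eqref{eq:chi},
\[
\cG\chi=1-m(|w|^2)|w'|^2+O\Big(\frac{\tau^2+\nu^{3/2}}a+\frac\nu{a^2}\Big)\ge\frac12-C\ell|v_s|^2 .
\]

In regime (A), note that
\[
v_s\cdot\nabla x_2=-x_2\,\partial_1k_s,\qquad v_s\cdot\nabla k_s=k_s\,\partial_1k_s,\qquad\partial_1k(\pm\sqrt3)=\mp\sqrt3/4 .
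\]
Take $\phi=x_2$ near $\sqrt3$ and $\phi=k_s$ near $-\sqrt3$. On fixed small neighbourhoods of these points, $|\nabla\phi|\asymp1$ and $\cG\phi=\beta\phi+O(\nu)$, with a coefficient $\beta\asymp1$. For a constant $L$, put $U=\phi^2/(L\nu)$. Then
\[
\cG\log(\phi^2+L\nu)=\frac{2\beta U}{1+U}+\frac{2|\nabla\phi|^2}L\,\frac{1-U}{(1+U)^2}+O(\sqrt\nu).
\]
If $L$ is large, the right side lies between two positive constants. Multiply each of the two logarithms by a fixed cutoff equal to one near its stagnation point, and let $F$ be the sum. Then $|F|+|\cG F|\le C\ell$. Near the stagnation points $\cG F\ge c$, and elsewhere $|v_s|\ge c$ by \eqref{eq:w}. This proves \eqref{eq:time}.

\emph{Step 2. One attempt to reach the axis.} In regime (A), let $a_0=\sqrt\nu$ and suppose that $S\le2t$ and $|\Psi_S|\le a_0$. In regime (B), let $a_0=a$ and $S=T_*$.

Let $\cN$ be a small simply connected neighbourhood of the closed arc $\cA$. For a constant $L$, let $S'$ be the first time after $S$ at which $Y\notin\cN$ or $|\Psi-\Psi_S|=L\sqrt\nu$, truncated at $T_0\wedge3t$. A branch of $\arg w$ is bounded and harmonic on $\cN$, and
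\[
\cG\arg w=(v_s+e_s)\cdot v=|v_s|^2+O(\tau^2+\nu^{3/2}).
\]
Hence $\E A\le C+o(1/\ell)\,\E[S'-S]$. Together with \eqref{eq:time}, this gives
\[
\E A\le C,\qquad\E[S'-S]\le C\ell,\qquad\E|\Psi_{S'}-\Psi_S|\le C\sqrt\nu,
\]
with constants independent of $L$. Fix $L$ large. By Markov's inequality, with probability at least $1/2$ we have $S'\le S+L\ell$, and either $S'=T_0$ or $Y_{S'}\notin\cN$. On $\Sigma\setminus\cN$ we have $|k_s|\ge c$. So in the second case $(Y_{S'})_2\le Ca_0$.

Near the axis the vertical drift is at most $Cx_2+C\nu^{3/2}$. Consider the event that the increment of $\sqrt{2\nu}\,W_2$ stays below $a_0$ on $[S',S'+1]$ and ends below $-L'a_0$. Since $a_0\ge\sqrt\nu$, this event has probability at least $ce^{-Ca_0^2/\nu}$. On it, Gr\"onwall's inequality keeps the height of the particle below $Ca_0$ until $T_0\wedge(S'+1)$, with $C$ independent of $L'$. For a large constant $L'$, this forces $T_0\le S'+1$.

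This proves the assertion in regime (B), where $a^2/\nu=t^{-1/3}/\tau$. In regime (A), it shows that with probability at least $c$ the particle reaches the axis before $|\Psi|$ exceeds $C\sqrt\nu$.

\emph{Step 3. Repeated attempts in regime (A).} Put $a_1=\tau\nu^{\eta/4}$, so that $a=o(a_1)$. Let $S_1$ be the first time after $T_*$ at which $|\Psi|=a_1$, truncated at $T_0\wedge2t$. For any stopping time $S\in[T_*,S_1]$, It\^o's formula for $\Psi^2$ on $[S,S_1]$ gives
\[
2\nu\,\E A\le a_1^2+C\nu a_1\E[S_1-S].
\]
By \eqref{eq:time},
\begin{equation}\label{eq:S1}
\E[S_1-S]\le C\ell a_1^2/\nu=o\big(1/(\nu\lambda)\big)=o(t).
\end{equation}
In particular $\PP[S_1=2t]\to0$.

Suppose that $\sqrt\nu<|\Psi_S|\le a$. By optional stopping and \eqref{eq:S1}, the probability that $|\Psi|$ reaches $a_1$ by time $S_1$, before it reaches $\sqrt\nu$, is at most
\[
\frac{a+C\ell a_1^2}{a_1}=o(1).
\]
Each time $|\Psi|$ reaches $\sqrt\nu$, Step 2 provides an attempt that succeeds with probability at least $c$. A failed attempt is stopped when $|\Psi|=C\sqrt\nu\le a$. So for every fixed $n$,
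\[
\PP\big[|\Psi_{S_1}|=a_1\big]\le(1-c)^n+n\,o(1).
\]
It follows that $S_1=T_0$ with probability tending to one. Markov's inequality and \eqref{eq:S1} complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Part (i).} Use \eqref{eq:refl}, and apply Theorem \ref{thm:LDP} to the closed set $\{\min\varphi_2\le0\}$ and the open set $\{\min\varphi_2<0\}$. The two infima of $\mathcal I$ agree. Indeed, a path of finite action that touches the axis can be pushed across it by a small smooth perturbation near a touching time. Since $u$ is smooth near the axis, the action changes arbitrarily little.

\emph{Part (iii).} This is regime (A). The function $f_0(u)=(e^{-2u}+e^{-u/2})^{-1}$ is admissible, and $e^{-u}f_0$ is integrable. The same is true of $f_0+\delta f_1$, for any $f_1\in C_c^\infty(\R)$ and small enough $\delta>0$. Also $e^{-5\lambda\tau/4}=o(\Pi(\tau))$. So Proposition \ref{prop:comp}, Lemma \ref{lem:avg} and linearity give
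\[
\frac{\E f(\xi)}{\Pi(\tau)}\longrightarrow\int_\R e^{-u}f(u)\,du
\]
for $f=f_0$ and for all $f\in C_c^\infty(\R)$. Thus the finite measures $f_0(u)\PP[\xi\in du]/\Pi(\tau)$ converge vaguely to $f_0(u)e^{-u}du$, and their total masses converge. Hence they converge weakly.

The function $\mathbf 1_{[\delta,\infty)}/f_0$ is bounded and almost everywhere continuous. Therefore
\[
\PP[\xi\ge\delta]\sim e^{-\delta}\,\Pi(\tau)\qquad\text{for every }\delta\ge0 .
\]
The event $\{\xi\ge\delta\}$ is $\{T_*\le t-\delta/(\nu\lambda)\}$. By \eqref{eq:refl}, \eqref{eq:upper} and Lemma \ref{lem:last}, for every $\delta>0$,
\[
(1-o(1))\,\PP[\xi\ge\delta]\le\Lambda^\nu(t)\le\PP[\xi\ge0].
\]
Letting $\delta\downarrow0$ proves (iii).

\emph{Part (ii).} For $t\ge\nu^{-3/5}$ the claim follows from (iii), with $\eta$ decreased if necessary. So we may assume regime (B). The function $e^{qu}$ is admissible for $q\ge3/4$, and $q-2\sqrt q\ge-1$. Proposition \ref{prop:comp} and Lemma \ref{lem:avg} give
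\begin{equation}\label{eq:mgf}
\log\E e^{q\xi}=(q-2\sqrt q+o(1))\lambda\tau\qquad(q\ge3/4).
\end{equation}
Taking $q=1$ and using \eqref{eq:upper}, we get $\Lambda^\nu(t)\le e^{-(1+o(1))\lambda\tau}$.

For the lower bound, fix $q>1$ and put $\delta=1-q^{-1/2}$. This is the derivative of $q-2\sqrt q$. Under the law tilted by $e^{q\xi}$, Chebyshev's inequality and \eqref{eq:mgf} show that $\xi/(\lambda\tau)\to\delta$ in probability. Undoing the tilt gives
\[
\PP[T_*\le(1-\delta/2)t]=\PP[\xi\ge\delta\lambda\tau/2]\ge e^{-(\sqrt q+o(1))\lambda\tau}.
\]
Since $\sqrt t\le\delta t/2$ eventually, Lemma \ref{lem:last} yields $\Lambda^\nu(t)\ge e^{-(\sqrt q+o(1))\lambda\tau}$. Let $q\downarrow1$ and recall that $\lambda\tau=D^2/(4\nu t)$. \qed

\appendix
\section{Auxiliary results on the averaged equation}

\begin{lemma}\label{lem:ric}
Let $F$ be positive and $C^2$ on $[0,Z_1]$. Suppose that $k_1^2F\le4(ZF')'\le k_2^2F$ for constants $k_1,k_2>0$. Then, with universal constants,
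\[
\frac{ck_1^2}{1+k_1\sqrt Z}\le\frac{F'}F\le\frac{Ck_2^2}{1+k_2\sqrt Z}.
\]
\end{lemma}

\begin{proof}
The function $F_j(Z)=I_0(k_j\sqrt Z)$ solves $4(ZF_j')'=k_j^2F_j$. The Wronskian $Z(F'F_j-FF_j')$ vanishes at zero. It is nondecreasing for $j=1$ and nonincreasing for $j=2$. So $F_1'/F_1\le F'/F\le F_2'/F_2$. Finally, $I_0'(z)/I_0(z)\asymp z/(1+z)$ for $z>0$.
\end{proof}

The next lemma is a Liouville--Green approximation with a Bessel comparison function; compare \cite[Chapter 12]{Olv}. We include the proof because $m$ is unbounded.

\begin{lemma}\label{lem:WKB}
Let $\Phi_z$ be as in \eqref{eq:Phi}, and let $\theta\to\infty$. Uniformly for $0<y\le y_\theta:=(\theta\log\theta)^{-1}$,
\begin{equation}\label{eq:WKB}
\Phi_{\theta^2}(1-y)\sim\frac{e^{\theta D}}{\sqrt{2\pi\theta}\,(\kappa\log\theta)^{1/4}} .
\end{equation}
For any positive $y=y(\theta)\to0$,
\begin{equation}\label{eq:WKBlog}
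\log\Phi_{\theta^2}(1-y)\sim\theta D .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_{\theta^2}$ and $y=1-Z$. Use the variable $\sigma=\int_0^{\sqrt Z}\sqrt{m(\varrho^2)}\,d\varrho$, and put $L=\sqrt{Zm(Z)}$. The equation becomes $(L\Phi_\sigma)_\sigma=\theta^2L\Phi$. Hence $F=\sqrt{L/\sigma}\,\Phi$ solves
\[
F_{\sigma\sigma}+\frac{F_\sigma}\sigma=(\theta^2+q)F,\qquad F(0)=1,\qquad
q=\frac{(\sqrt L)_{\sigma\sigma}}{\sqrt L}+\frac1{4\sigma^2}.
\]
Near zero, $L/\sigma$ is a smooth even function of $\sigma$, so $q$ is bounded there. Near $Z=1$, \eqref{eq:m} gives $|q|\le C(ym)^{-2}$. Therefore
\[
\int_0^\sigma|q|\le\frac C{y\log^{3/2}(e/y)} .
\]

By variation of constants, $P(\sigma)=F(\sigma)/I_0(\theta\sigma)$ satisfies
\[
P(\sigma)=1+\int_0^\sigma q(u)P(u)\bigg(uI_0(\theta u)^2\int_u^\sigma\frac{du'}{u'I_0(\theta u')^2}\bigg)du .
\]
Let $K_0$ be the modified Bessel function of the second kind. The bracket is at most $uI_0(\theta u)K_0(\theta u)\le C/\theta$. By Gr\"onwall's inequality, uniformly for $y\ge y_\theta$,
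\begin{equation}\label{eq:bessel}
\Phi=\big(1+O((\log\theta)^{-1/2})\big)\sqrt{\sigma/L}\;I_0(\theta\sigma).
\end{equation}
At $y=y_\theta$ we have $L\sim\sqrt{\kappa\log\theta}$ and $\theta(D-\sigma)\le C\theta y_\theta\sqrt{\log\theta}\to0$. Since $I_0(z)\sim e^z/\sqrt{2\pi z}$, this proves \eqref{eq:WKB} at $y=y_\theta$.

As $m$ is increasing, Lemma \ref{lem:ric} gives $0\le\Phi'/\Phi\le C\theta\sqrt m$ for $Z\ge1/2$. So $\log\Phi$ varies by at most $C\theta y_\theta\sqrt{\log\theta}=o(1)$ over $0<y\le y_\theta$. This proves \eqref{eq:WKB}. Finally, \eqref{eq:WKBlog} follows from \eqref{eq:WKB} and \eqref{eq:bessel}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{CR} B. Cantwell and N. Rott. The decay of a viscous vortex pair. \emph{Phys. Fluids} 31 (1988).

\bibitem{CL} E. A. Carlen and M. Loss. Optimal smoothing and decay estimates for viscously damped conservation laws, with applications to the 2-D Navier--Stokes equation. \emph{Duke Math. J.} 81 (1995).

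\bibitem{CS} S. Ceci and C. Seis. On the dynamics of vortices in viscous 2D flows. \emph{Math. Ann.} 388 (2024). arXiv:2203.07185.

\bibitem{CG} C. Chen and H. Ge. Sample-path large deviation principle for a 2-D stochastic interacting vortex dynamics with singular kernel. arXiv:2205.11013.

\bibitem{CuS} M. Cule and R. Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. \emph{Electron. J. Stat.} 4 (2010).

\bibitem{DR} I. Delbende and M. Rossi. The dynamics of a viscous vortex dipole. \emph{Phys. Fluids} 21 (2009).

\bibitem{DZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and Applications}, 2nd ed. Springer, 1998.

\bibitem{DD} M. Dolce and M. Donati. Viscous vortex crystals. arXiv:2602.23134.

\bibitem{DG} M. Dolce and T. Gallay. The long way of a viscous vortex dipole. arXiv:2407.13562.

\bibitem{RST} G. dos Reis, W. Salkeld and J. Tugaut. Freidlin--Wentzell LDP in path space for McKean--Vlasov equations and the functional iterated logarithm law. \emph{Ann. Appl. Probab.} 29 (2019).

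\bibitem{FW} M. I. Freidlin and A. D. Wentzell. \emph{Random Perturbations of Dynamical Systems}, 3rd ed. Springer, 2012.

\bibitem{New} From Navier--Stokes to point vortex dynamics without asymptotic expansions. Preprint, arXiv:2612.38203.

\bibitem{GG} I. Gallagher and T. Gallay. Uniqueness for the two-dimensional Navier--Stokes equation with a measure as initial vorticity. \emph{Math. Ann.} 332 (2005).

\bibitem{Gal} T. Gallay. Interaction of vortices in weakly viscous planar flows. \emph{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{HIP} S. Herrmann, P. Imkeller and D. Peithmann. Large deviations and a Kramers' type law for self-stabilizing diffusions. \emph{Ann. Appl. Probab.} 18 (2008).

\bibitem{Kent} J. T. Kent. Eigenvalue expansions for diffusion hitting times. \emph{Z. Wahrsch. Verw. Gebiete} 52 (1980).

\bibitem{KX} R. Krasny and L. Xu. Vorticity and circulation decay in the viscous Lamb dipole. \emph{Fluid Dyn. Res.} 53 (2021).

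\bibitem{Mar} C. Marchioro. On the inviscid limit for a fluid with a concentrated vorticity. \emph{Comm. Math. Phys.} 196 (1998).

\bibitem{MP} C. Marchioro and M. Pulvirenti. Hydrodynamics in two dimensions and vortex theory. \emph{Comm. Math. Phys.} 84 (1982).

\bibitem{Olv} F. W. J. Olver. \emph{Asymptotics and Special Functions}. Academic Press, 1974.

\bibitem{PSV} G. C. Papanicolaou, D. Stroock and S. R. S. Varadhan. Martingale approach to some limit theorems. In \emph{Papers from the Duke Turbulence Conference}. Duke University, 1977.

\bibitem{RY} P. B. Rhines and W. R. Young. How rapidly is a passive scalar mixed within closed streamlines? \emph{J. Fluid Mech.} 133 (1983).

\bibitem{Yan} S. Yan. Large deviations for Hamiltonian systems on intermediate time scales. \emph{Stoch. Dyn.} (2022).

\bibitem{ZZ} P. Zhang and Y. Zhang. Long time evolution of a pair of 2D viscous point vortices. arXiv:2510.03991.

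\end{thebibliography}
\end{document}
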